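\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Z}{\mathbb Z}

\title[Finite convergent weight-reducing rewriting systems]
{A classification of the groups presented by finite\\ convergent weight-reducing rewriting systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group is presented by a finite convergent weight-reducing rewriting system if and only if it is finitely generated, it is virtually free, and its non-trivial elements of finite order have finite centralizers. Thus the two restrictions found by Diekert and by Madlener and Otto in the 1980s are the only ones. The same groups are exactly the finitely generated subgroups of groups presented by finite convergent length-reducing rewriting systems, and each of them has a length-reducing system after taking the free product with a free group of finite rank. This solves the classification problem for length-reducing systems up to a free factor. Given a finite graph of finite groups, membership of its fundamental group in the class can be decided in polynomial time.
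\end{abstract}

\maketitle

\section{Introduction}

A rewriting system is \emph{weight-reducing} if its letters can be given positive integer weights so that every rule lowers the total weight of a word. It is \emph{length-reducing} if all the weights can be taken equal to one. A finite convergent system of either kind computes normal forms in linear time. The following problem dates from the 1980s \cite{MO87,MO89}.

\begin{problem}\label{prob}
Characterise algebraically the groups presented by finite convergent length-reducing, or more generally weight-reducing, rewriting systems.
\end{problem}

Following \cite{EP21}, we call the groups that arise in the length-reducing case \emph{fclrrs groups}. Two restrictions on them were found early. Diekert \cite{Diekert} proved that they are virtually free, and Madlener and Otto \cite{MO88} proved that their elements of infinite order have cyclic centralizers. The standard examples are the \emph{plain} groups, that is, the free products of finitely many finite or infinite cyclic groups. Madlener and Otto \cite{MO87} conjectured that there are no others; see also \cite[Open Problem~41]{Kfoury}. Plainness was established for systems with short rules by Avenhaus, Madlener and Otto \cite{AMO}, by Eisenberg and Piggott \cite{EisP}, and by Elder and Piggott \cite{EP20}. Elder and Piggott \cite{EP21} then characterised the inverse-closed systems geometrically, and proposed looking for further properties that separate fclrrs groups from other virtually free groups.

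We solve Problem~\ref{prob} for weight-reducing systems, and we solve it up to a free factor for length-reducing systems. The first step is a translation into geometry. Call a directed graph with weighted edges \emph{geodetic} if from any vertex to any other there is exactly one directed path of least weight.

\begin{restatable}[Geometric characterisation]{theoremx}{ThmA}\label{thmA}
A group is presented by a finite convergent weight-reducing rewriting system if and only if it is hyperbolic and has a geodetic weighted Cayley digraph. It is an fclrrs group if and only if this holds with all weights equal to one.
\end{restatable}

This is a directed, weighted form of an argument of Papasoglu \cite{Pap}, which Elder, Piggott and Townsend \cite{EPT} developed further. Our main result determines when such a digraph exists.

\begin{restatable}[Algebraic characterisation]{theoremx}{ThmB}\label{thmB}
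For a finitely generated group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is presented by a finite convergent weight-reducing rewriting system;
\item $G$ is virtually free and has no subgroup $\Z\times\Z/p\Z$ with $p$ prime;
\item $G$ is virtually free and each non-trivial element of finite order has finite centralizer.
\end{enumerate}
\end{restatable}

Weights can be traded for extra free generators, and this gives the following.

\begin{restatable}[Length-reducing systems]{theoremx}{ThmC}\label{thmC}
For a finitely generated group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ satisfies the conditions of Theorem~\ref{thmB};
\item $G\ast F$ is an fclrrs group for some free group $F$ of finite rank;
\item $G$ embeds in an fclrrs group.
\end{enumerate}
\end{restatable}

So every restriction on fclrrs groups that passes to finitely generated subgroups, or just to free factors, follows from the two already known. The class in Theorem~\ref{thmB} is much larger than the class of plain groups. For instance, it contains every amalgam $A\ast_C B$ of finite groups in which $C$ is malnormal in $B$. In particular the answer to Problem~\ref{prob} is not the conjectured one (see Remark~\ref{rem:amalgam}). The class is nevertheless easy to recognise.

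\begin{restatable}[Detecting the class]{theoremx}{ThmD}\label{thmD}
There is a polynomial time algorithm that takes a finite graph of finite groups, with the groups and homomorphisms given by tables, and decides whether its fundamental group satisfies the conditions of Theorem~\ref{thmB}.
\end{restatable}

Two earlier constructions are close to ours. Gilman, Hermiller, Holt and Rees \cite{GHHR} showed that every finitely generated virtually free group has a finite length-reducing system that rewrites each word to a geodesic, but their geodesics are not unique. Carvalho \cite{Carvalho} recently found a Cayley graph of the non-plain group $(\Z/4\Z)\ast_{\Z/2\Z}S_3$ in which all elements but one have a unique geodesic.

The difficulty in Theorem~\ref{thmB} is as follows. Because of edge stabilizers, a path in the Bass--Serre tree of $G$ can be followed in a Cayley graph in many ways. Condition (3) says that long arcs of the tree have trivial stabilizers, so the ambiguity disappears if we slide a long arc along the path, as in a de Bruijn graph. However, there are many orbits of long arcs, while a Cayley digraph has one orbit of vertices. Identifying the orbits creates shortcuts, and competing shortcuts create new ties. In Section~\ref{sec:proof} we arrange that the useful shortcuts never compete. Two geodesics with the same endpoints then differ in boundedly many vertices, and Proposition~\ref{prop:ties} removes the remaining ties.

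We do not determine whether $F$ can always be omitted in Theorem~\ref{thmC}. By Theorem~\ref{thmB}, this is the question of whether weight-reducing and length-reducing systems present the same groups.

\section{Preliminaries}

We refer to \cite{BO} for rewriting systems, \cite{BH} for hyperbolic groups and \cite{Serre} for groups acting on trees.

A finite \emph{rewriting system} $(\Sigma,T)$ consists of a finite alphabet $\Sigma$ and a finite set $T\subseteq\Sigma^*\times\Sigma^*$ of rules. A rule $(\ell,r)$ allows a factor $\ell$ of a word to be replaced by $r$, and a word is \emph{irreducible} if no rule applies to it. The system \emph{presents} the monoid with generators $\Sigma$ and relations $\ell=r$. A \emph{weight} is a function $w\colon\Sigma\to\Z_{>0}$, extended additively to words. The system is \emph{weight-reducing} if there is a weight with $w(\ell)>w(r)$ for all rules. Rewriting then always terminates, and the system is \emph{convergent} when each element of the monoid has exactly one irreducible representative.

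We use two results about fclrrs groups.

\begin{theorem}[Diekert {\cite[Theorem 5]{Diekert}}; Madlener and Otto {\cite[Corollary 2.4]{MO88}}]\label{thm:known}
An fclrrs group is virtually free, and the centralizer of each of its elements of infinite order is isomorphic to $\Z$.
\end{theorem}

Let $\Sigma\subseteq G\setminus\{1\}$ be a finite set that generates the group $G$ as a monoid, and let $w$ be a weight. The \emph{weighted Cayley digraph} $\Gamma(G,\Sigma,w)$ has vertex set $G$ and an edge of weight $w(s)$ from $g$ to $gs$ for all $g\in G$ and $s\in\Sigma$. Paths in it are always directed. We write $d(g,h)$ for the least weight of a path from $g$ to $h$. A path that attains it is a \emph{geodesic}, and so is its label.

The function $d$ satisfies the triangle inequality but need not be symmetric. It is bounded above and below by positive multiples of a word metric, so geodesics are uniform quasi-geodesics. We will use the stability of quasi-geodesics \cite[Theorem III.H.1.7]{BH}: in a hyperbolic space, a quasi-geodesic and a geodesic with the same endpoints are at bounded Hausdorff distance.

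\section{Geometry of weighted Cayley digraphs}

\ThmA*

\begin{proof}
Suppose a finite convergent weight-reducing system presents $G$. The irreducible word representing an element is its unique representative of least weight. So the irreducible letters represent distinct non-trivial elements, and they define a geodetic weighted Cayley digraph. A word representing $1$ is reduced to the empty word in linearly many steps. Since the inverse of each letter equals a fixed word, $G$ satisfies a linear isoperimetric inequality, and so it is hyperbolic.

Conversely, let $G$ be hyperbolic and $\Gamma(G,\Sigma,w)$ geodetic. Let $T$ consist of the pairs $(\ell,r)$ in which $\ell$ is a non-geodesic word whose proper factors are geodesic, and $r$ is the geodesic representing the same element. The rules reduce the weight $w$, and the irreducible words are the geodesics. Hence $(\Sigma,T)$ is convergent and presents $G$. It remains to bound the length of $\ell$.

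Let $x_0,\dots,x_n$ be a path labelled by $\ell$, and let $\gamma$ be the geodesic from $x_0$ to $x_n$. No $x_i$ with $0<i<n$ lies on $\gamma$, since otherwise $\ell$ would be geodesic. By stability there is an integer $C$, independent of $\ell$, such that for each $i<n$ some vertex $y_i$ of $\gamma$ satisfies $d(x_i,y_i)\leq C$ and $d(y_i,x_i)\leq C$. Put $t(v)=d(x_0,v)$, so that $|t(x_i)-t(y_i)|\leq C$.

Consider the indices strictly between $0$ and $n$ that are divisible by $3C+1$. If $i<j$ are two of them, then $y_i$ precedes $y_j$ on $\gamma$, and so
\[\epsilon(i,j)=t(x_i)+d(x_i,y_j)-t(y_j)\in\{0,1,\dots,2C\}.\]
If $n$ is large in terms of $C$, Ramsey's theorem gives four such indices $a<b<c<e$ on which $\epsilon$ has a constant value $\epsilon_0$. We form two paths from $x_a$ to $y_e$. The first follows $x_a,\dots,x_c$ and then a geodesic. The second follows a geodesic to $y_b$ and then $\gamma$. Both have weight $\epsilon_0+t(y_e)-t(x_a)=d(x_a,y_e)$, so they coincide. This path visits $y_b$ before $x_c$, because
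\[\epsilon_0+t(y_b)\leq 3C+t(x_b)<t(x_c).\]
Thus $x_c$ lies on $\gamma$, a contradiction.

Neither direction changes the weights, so the second statement follows too.
\end{proof}

\begin{proposition}[Removing weights]\label{prop:subdivide}
If $\Gamma(G,\Sigma,w)$ is geodetic and $F$ is free of rank $\sum_{s\in\Sigma}(w(s)-1)$, then $G\ast F$ has a geodetic Cayley digraph with all weights equal to one.
\end{proposition}

\begin{proof}
Let $F$ have basis $\{t_{s,i}\mid s\in\Sigma,\ 0<i<w(s)\}$, and put $t_{s,0}=1$ and $t_{s,w(s)}=s$. Let $\Gamma'$ be the digraph on $G\ast F$ defined by right multiplication by the elements $t_{s,i-1}^{-1}t_{s,i}$ for $1\leq i\leq w(s)$. The paths $gt_{s,0},\dots,gt_{s,w(s)}$ with $g\in G$ form a subgraph $\Omega$. It is obtained from $\Gamma(G,\Sigma,w)$ by subdividing each edge into edges of weight one.

The digraph $\Omega$ is strongly connected and geodetic. Indeed, a geodesic either stays inside one subdivided edge, or it runs to the first available vertex of $G$, follows a geodesic of $\Gamma(G,\Sigma,w)$, and then follows part of the subdivided edge containing its endpoint.

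Each edge of $\Gamma'$ lies in exactly one of the translates $h\Omega$, which are indexed by the cosets $hG$. A vertex $x$ lies in those indexed by $xG$ and by $xt^{-1}G$ for $t$ in the basis of $F$. The incidence graph of vertices and translates is therefore the Bass--Serre tree of $G\ast F$, viewed as a graph of groups with vertex groups $G$ and $1$ joined by $1+\operatorname{rank}F$ edges. So $\Gamma'$ is a tree of copies of $\Omega$ joined at single vertices, and it is strongly connected and geodetic.
\end{proof}

\begin{definition}[Nearly geodetic]
A weighted Cayley digraph is \emph{nearly geodetic} if there is an integer $M$ such that the vertex sets of any two geodesics with the same endpoints have symmetric difference of size at most $M$.
\end{definition}

\begin{proposition}[Breaking ties]\label{prop:ties}
A group with a nearly geodetic weighted Cayley digraph has a geodetic one.
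\end{proposition}

\begin{proof}
Let $\Gamma(G,\Sigma,w)$ be nearly geodetic with constant $M$, and write $|g|=d(1,g)$. Call a geodesic \emph{ambiguous} if another geodesic has the same endpoints. Then
\begin{equation}\label{eq:amb}
\text{a geodesic has at most $M$ pairwise edge-disjoint ambiguous subpaths.}
\end{equation}
To see this, replace all of these subpaths at once. The vertices of a geodesic have distinct distances from its start, so each replacement contributes a different vertex to the symmetric difference.

Call $p\in G\setminus\{1\}$ \emph{prime} if $1$ and $p$ are the only vertices common to all geodesics from $1$ to $p$. Let $\gamma$ be one of these geodesics. Each interior vertex of $\gamma$ is missed by another of them, so it is interior to an ambiguous subpath of $\gamma$ with at most $M+1$ edges. By \eqref{eq:amb}, the length of $\gamma$ is bounded. Hence the set $\Sigma'$ of primes is finite.

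For $g\in G$, the vertices common to all geodesics from $1$ to $g$ cut $g$ into a product of primes, which we call its \emph{standard word}. In particular $\Sigma'$ generates $G$ as a monoid.

Call a prime \emph{tied} if its geodesics are ambiguous. Put $\beta(p)=|p|^2$ if $p$ is tied, and $\beta(p)=0$ otherwise. Choose integers $B\geq\max\beta$ and $K>2B(M+1)$, and define a weight on $\Sigma'$ by
\[w'(p)=K|p|-\beta(p).\]
We claim that the standard word is the only word of least $w'$-weight representing $g$. Its weight is at most $K|g|$. Let $p_1\cdots p_n$ be any word over $\Sigma'$ representing $g$, and let $E=\sum|p_i|-|g|$ be its \emph{excess}.

Suppose $E\geq1$. By \eqref{eq:amb}, a factor containing $M+1$ tied letters has excess at least one. The excesses of disjoint factors sum to at most $E$, so the word has fewer than $(E+1)(M+1)$ tied letters. Its weight is therefore at least $K|g|+KE-2EB(M+1)>K|g|$.

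Suppose $E=0$. Then any choice of geodesics for $p_1,\dots,p_n$ concatenates to a geodesic for $g$. Since the $p_i$ are prime, each vertex common to all geodesics for $g$ is one of the products $p_1\cdots p_i$. So the word arises from the standard word by replacing some letters $p$ with products $q_1\cdots q_m$, where $m\geq2$ and $\sum|q_j|=|p|$. Such a prime $p$ has a geodesic with an interior vertex, so it is tied, and
\[\sum\beta(q_j)\leq\sum|q_j|^2<|p|^2=\beta(p).\]
Every replacement therefore increases the weight. This proves the claim, so $\Gamma(G,\Sigma',w')$ is geodetic.
\end{proof}

\section{Centralizers and arcs in trees}\label{sec:trees}

A finitely generated virtually free group $G$ acts on a locally finite tree $X$ with finite vertex stabilizers and finitely many orbits of vertices \cite{KPS}. An \emph{arc} in $X$ is a finite oriented path without backtracking. A subarc always inherits its orientation.

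\begin{lemma}\label{lem:central}
For such an action, the following are equivalent:
\begin{enumerate}
\item $G$ has no subgroup $\Z\times\Z/p\Z$ with $p$ prime;
\item each non-trivial element of finite order has finite centralizer;
\item there is $k\geq1$ such that only the identity fixes an arc of length $k$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
An infinite subgroup of $G$ contains an element of infinite order, so (1) implies (2).

Assume (2), and let $g\neq1$ have finite order. If $g$ fixes the vertex $hx$, then $h^{-1}gh$ lies in the finite stabilizer of $x$. For fixed $x$, this leaves finitely many choices of $h$. So $g$ fixes finitely many vertices. Elements that fix a vertex fall into finitely many conjugacy classes, and (3) follows.

Finally, suppose $t$ has infinite order and commutes with an element $g$ of prime order. Then $g$ fixes some vertex $x$, and hence the unbounded set $\{t^nx\}$. So (3) implies (1).
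\end{proof}

For the rest of this section, assume that these conditions hold and that $G$ is not virtually cyclic. After passing to the minimal invariant subtree and suppressing vertices of degree two, we may assume that \emph{all vertices of $X$ have degree at least three}. The action may invert edges. Fix $k$ as in Lemma~\ref{lem:central}(3) for this tree.

An arc $q$ is \emph{ahead of} an arc $p$ if there is an arc of the form $pcq$. We call $c$ the \emph{connector}; it may have length zero.

\begin{lemma}\label{lem:connect}
There is a constant $c_0$ such that, for any arcs $p,q$ of positive length, some translate of $q$ is ahead of $p$ with a connector of length at most $c_0$.
\end{lemma}

\begin{proof}
Only the last edge $e$ of $p$ and the first edge $f$ of $q$ matter. There are finitely many orbits of oriented edges, so it suffices to find a translate of $f$ ahead of $e$. The group $G$ is non-elementary hyperbolic, so the pairs of fixed ends of its elements of infinite order are dense in $\partial X\times\partial X$ \cite[8.2.G]{Gromov}. Choose $h$ whose attracting end lies beyond $e$ and whose repelling end lies behind $f$. Then $h^nf$ points away from the repelling end and tends to the attracting end, so it is ahead of $e$ for large $n$.
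\end{proof}

The next lemma is a version of the standard fact that random words have small cancellation.

\begin{lemma}\label{lem:generic}
For each $n$ and all sufficiently large $\lambda$, there are arcs $z_1,\dots,z_n$ of length $\lambda$ with the following property. If $gz_i$ and $z_j$ have at least $\lambda/100$ unoriented edges in common, then $i=j$ and $g=1$.
\end{lemma}

\begin{proof}
Build an arc $z$ of length $n\lambda$ from a fixed vertex, choosing each edge uniformly among those that do not backtrack, and cut it into $n$ equal parts. Put $m=\lceil\lambda/100\rceil$, and assume $m\geq2k$. If the property fails, some $g\neq1$ maps a subarc $p$ of $z$ of length $m$ onto a subarc $q$ or onto its reverse. Inverting $g$ if necessary, we may assume that $p$ starts no later than $q$. If the orientation is preserved then $p\neq q$, by the choice of $k$.

In both cases, each of the last $\lfloor m/2\rfloor$ edges of $q$ is the image under $g$ of an earlier edge of $z$. Fix the positions of $p$ and $q$, and the orientation. Once the first $k$ of these $\lfloor m/2\rfloor$ edges have been chosen, $g$ is determined, and each remaining one is forced. There are at least two options at each step. So the property fails with probability at most $2(n\lambda)^2\,2^{k-\lfloor m/2\rfloor}$, which tends to zero.
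\end{proof}

\section{Proving Theorems~\ref{thmB} and~\ref{thmC}}\label{sec:proof}

We keep the group $G$, the tree $X$ and the integer $k$ of Section~\ref{sec:trees}, and fix a vertex $o$. The aim is to construct a nearly geodetic weighted Cayley digraph for $G$.

\subsection{Crossings}

Take $49$ arcs of length $\lambda$ from Lemma~\ref{lem:generic}, and call their translates \emph{generic}. Two distinct generic arcs share fewer than $\lambda/100$ edges. Until $\lambda$ is fixed, we call a length \emph{small} if it is bounded independently of $\lambda$.

Choose seven distinct edges that point away from $o$ and are equally far from it, and index them by $\Z/7\Z$. The half-trees beyond them are disjoint. By Lemma~\ref{lem:connect}, we may translate seven of the $49$ arcs to arcs $z_i$, $i\in\Z/7\Z$, with $z_i$ ahead of the $i$th edge and with small connectors.

For $g\in G$, we call the arcs $gz_i$ the \emph{legs} of $g$. A leg is traversed \emph{outwards} in its own direction, and \emph{inwards} in the other. For $i\neq j$, the \emph{crossing} $(g,i,j)$ is the arc that runs inwards along $gz_i$, then along an arc of small positive length called its \emph{body}, and then outwards along $gz_j$. The arc determines the triple. The reverse of a crossing is a crossing. A \emph{crossing of} an arc $P$ is a crossing that is a subarc of $P$.

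\begin{lemma}\label{lem:separate}
If $\lambda$ is large, two distinct crossings of an arc share fewer than $\lambda/10$ edges.
\end{lemma}

\begin{proof}
An arc traverses at most one leg of $g$ inwards and at most one outwards. So the two crossings belong to different elements of $G$, and their legs are four distinct generic arcs. They share at most $4\lambda/100$ edges outside their bodies.
\end{proof}

The crossings of $P$ thus occur in a linear order, and their bodies are disjoint. A \emph{gap} of $P$ is the subarc between the bodies of two consecutive crossings. By Lemma~\ref{lem:separate}, the subarc between the bodies of two crossings is a gap exactly when it contains no crossing.

For $i,l\in\Z/7\Z$, say that $l$ \emph{beats} $i$ if $l-i\in\{1,2,4\}$. No two indices beat each other. Every non-zero residue is a difference of two elements of $\{1,2,4\}$, so for any distinct $i,j$ there is an index $\omega(i,j)$ that beats both. (This is the Paley tournament, familiar from Sch\"utte's problem \cite{Erdos}.)

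\subsection{States and links}

A \emph{train} is an arc of length $2k$. A \emph{state} is a train or a crossing. The group $G$ acts freely on the states. There are $42$ orbits of crossings, and the total number $n$ of orbits does not depend on $\lambda$.

We give each state a \emph{side arc}. The side arc of $(g,i,j)$ is the leg $gz_{\omega(i,j)}$. The side arc of a train is an edge that leaves its midpoint and does not lie on the train in either direction. We choose these edges equivariantly.

Let $u_1,\dots,u_n$ represent the orbits of states. To the $42$ crossings among them, assign the $42$ unused generic arcs, writing $y_m$ for the arc assigned to $u_m$. If $u_m$ is a train, let $y_m$ be any crossing. Choose $n$ distinct edges that point away from $o$ and are equally far from it. Translate $y_m$ so that it is ahead of the $m$th edge. Then translate $u_m$ so that the reverse of its side arc is ahead of $y_m$. By Lemma~\ref{lem:connect}, all the connectors may be taken small.

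Define an equivariant map $\varphi$ from the states to $G$ by $\varphi(gu_m)=g$. Let $u=gu_m$ and $v=gu_{m'}$ be distinct states with the same image. Their \emph{link} $L(u,v)$ is the arc consisting of the following four arcs, in order, separated by small connectors:
\[\text{the side arc of }u,\qquad \text{the reverse of }gy_m,\qquad gy_{m'},\qquad \text{the reverse of the side arc of }v.\]

\begin{lemma}\label{lem:links}
Let $\lambda$ be large. If $u$ or $v$ is a train, then $L(u,v)$ contains a crossing. If $u$ and $v$ are crossings, then $L(u,v)$ contains no crossing, and it is not the link of any other pair of crossings.
\end{lemma}

\begin{proof}
The first statement holds by the choice of $y_m$. If $u$ and $v$ are crossings, then $L(u,v)$ consists of four generic arcs and small connectors. Any generic arc inside it shares at least $\lambda/100$ edges with one of the four, and so equals it. Thus it contains just two legs, the first traversed outwards and the second inwards, and these do not form a crossing. Its second and third generic arcs determine $g$, $m$ and $m'$.
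\end{proof}

Fix $\lambda>k$ large enough for Lemmas~\ref{lem:separate} and~\ref{lem:links}. Fix an integer $R$ such that all links have length at most $R-2$; in particular $R>\lambda$. Put $Q=3R+1$.

\subsection{Moves and itineraries}

There are four types of \emph{move} from a state $u$ to a state $v$. Each move has a weight, and an arc called its \emph{trace}.
\begin{enumerate}
\item[(M1)] Both states are trains, and some arc of length $2k+1$ begins with $u$ and ends with $v$. The trace is the edge from the midpoint of $u$ to the midpoint of $v$. The weight is $Q$.
\item[(M2)] Here $u=(g,i,j)$, $v$ is a train, and some arc of length $R+k$ begins with $gz_j$ and ends with $v$. The trace consists of the first $R$ edges of that arc. The weight is $Q$.
\item[(M3)] Here $u$ is a train, $v=(g,i,j)$, and some arc of length $R+k$ begins with $u$ and ends with the reverse of $gz_i$. The trace consists of the last $R$ edges of that arc. The weight is $Q$.
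\item[(M4)] Here $u=(g,i,j)$, $v=(g',i',j')$, and some arc of length less than $2R$ begins with $gz_j$, ends with the reverse of $g'z_{i'}$, and contains no crossing. The trace is that arc. The weight is $1$.
\end{enumerate}
Moves of the first three types are \emph{train moves}. There are finitely many orbits of moves.

An \emph{itinerary} is a sequence of moves $v_1\to v_1',\ \dots,\ v_m\to v_m'$ such that $\varphi(v_i')=\varphi(v_{i+1})$ for all $i<m$. Its weight is the sum of the weights of its moves. It has a \emph{switch} wherever $v_i'\neq v_{i+1}$. Itineraries will correspond to paths in our Cayley digraph, and the switches are the shortcuts created by identifying orbits.

We now define the \emph{trace} $P$ of an itinerary. List the traces of its moves, inserting $L(v_i',v_{i+1})$ at each switch. If the first state is a crossing, put its inward leg at the start of the list. If the last state is a crossing, put its outward leg at the end. Note that no state lies between two links.

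At a train, consecutive arcs of the list meet at its midpoint. They use two different edges among the side arc and the two middle edges of the train. At a crossing $(g,i,j)$, one arc ends by running inwards along a leg of $g$, and the next begins by running outwards along a different leg of $g$. We join them by the body between these legs. The result $P$ has no backtracking, so it is an arc.

A state $(g,i,j)$ of the itinerary gives rise to a crossing of $P$. This is $(g,i,\omega(i,j))$ if a switch follows the state, $(g,\omega(i,j),j)$ if a switch precedes it, and $(g,i,j)$ otherwise.

\subsection{The cost of an arc}

\begin{definition}[Cost]
Let $P$ be any arc. A vertex of $P$ is \emph{remote} if its distance from the body of every crossing of $P$ is at least $R$. An edge of $P$ is \emph{slow} if it has a remote endpoint. A gap is \emph{short} if its length is less than $2R$, or equivalently if it has no remote vertex. The gap between crossings $(g,i,l)$ and $(g',l',j)$ is \emph{free} if it equals $L(u,v)$ for states of the form
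\[u=(g,i,a),\qquad v=(g',b,j).\]
The \emph{cost} of $P$ is
\[N(P)=Q\cdot\#\{\text{slow edges}\}+\#\{\text{short gaps that are not free}\}.\]
\end{definition}

A free gap is short, and it determines $u$ and $v$ by Lemma~\ref{lem:links}. It can be passed at no cost by a switch. The next lemma says that two such switches never compete, and it is the reason for using seven legs.

\begin{lemma}\label{lem:tournament}
No crossing of an arc is adjacent to two free gaps.
\end{lemma}

\begin{proof}
If a free gap follows $(g,i,j)$, then $j=\omega(i,a)$ for some $a$, so $j$ beats $i$. If a free gap precedes $(g,i,j)$, then $i=\omega(b,j)$ for some $b$, so $i$ beats $j$.
\end{proof}

\begin{definition}[Canonical states]
The \emph{canonical states} of an arc $P$ are the trains in $P$ with remote midpoint, the crossings of $P$ adjacent to no free gap, and the two states $u,v$ of each free gap.
\end{definition}

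We \emph{locate} a train at its midpoint, and any other canonical state at the body of the corresponding crossing of $P$. By Lemma~\ref{lem:tournament}, each body carries exactly one canonical state. That state has the same outward leg as the crossing unless a free gap follows, and the same inward leg unless a free gap precedes.

\begin{lemma}\label{lem:upper}
List the canonical states of $P$ in order of location. Any two consecutive ones are joined by a move or have the same image under $\varphi$. These moves have total weight at most $N(P)$.
\end{lemma}

\begin{proof}
The two states of a free gap have the same image. The states on either side of any other short gap are joined by a move (M4). In a gap that is not short, the remote vertices form an interval whose ends are at distance $R$ from the two bodies. Here we use a move (M2), then moves (M1), and then a move (M3). The parts of $P$ before the first body and after the last are treated in the same way, as is an arc with no crossing. Each train move used covers a different slow edge.
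\end{proof}

Now consider an itinerary with trace $P$. The trace of each move (M4) is a short gap of $P$. By Lemma~\ref{lem:links}, the link at a switch between two crossings is a free gap of $P$. We call the link at any other switch a \emph{train link}.

A train move is \emph{good} if its trace contains a slow edge of $P$. A move (M4) is \emph{good} if its trace is not a free gap of $P$. All other moves are \emph{bad}. We record three facts.
\begin{enumerate}
\item[(F1)] \emph{Every remote vertex is the midpoint of a train of the itinerary. Every slow edge lies in the trace of a train move, and each such trace has at most one slow edge.} Indeed, bodies, legs of crossings, short gaps and links have no remote vertices; for train links this uses Lemma~\ref{lem:links}. On the trace of a move (M2) or (M3), only the midpoint of the train can be remote.
\item[(F2)] \emph{The trace of a good train move shares no edge with a body or with a short gap.} This trace has length at most $R$ and has a remote endpoint. So it meets a body at most in its other endpoint, and a gap containing it is not short.
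\item[(F3)] \emph{If a train occurs at a switch, then the move adjacent to that train is bad.} The link contains a crossing, so the midpoint of the train is within $R-2$ of a body. Neither the midpoint nor its neighbours are remote.
\end{enumerate}

\begin{lemma}\label{lem:lower}
An itinerary with trace $P$ and with $b$ bad moves has weight at least $N(P)+b$.
\end{lemma}

\begin{proof}
Let $a_1$ and $b_1$ count the good and bad train moves, and let $a_2$ and $b_2$ count the good and bad moves (M4). By (F1), $P$ has exactly $a_1$ slow edges.

Consider a short gap that is neither free nor the trace of a move (M4). By (F2), each of its edges lies in a train link or in the trace of a bad train move. By (F3), every train link is adjacent to a bad train move. The trace of a train move and the links adjacent to it have at most $3R$ edges in total. So there are at most $3Rb_1$ such gaps, and
\[N(P)\leq Qa_1+a_2+3Rb_1.\]
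The weight of the itinerary is $Q(a_1+b_1)+a_2+b_2$, and $Q=3R+1$.
\end{proof}

\begin{lemma}\label{lem:rigid}
There is a constant $C_0$ with the following property. If an itinerary has trace $P$ and $b$ bad moves, then its set of states and the set of canonical states of $P$ differ in at most $C_0(b+1)$ elements.
\end{lemma}

\begin{proof}
Locate the states of the itinerary at the corresponding midpoints and bodies on $P$. Call a location \emph{clear} if it is more than $2R$ from the ends of $P$ and from the traces of all bad moves. The number of states of either kind at other locations is at most a constant times $b+1$. So it suffices to show that the two sets agree at clear locations. By (F3), a clear location is more than $R$ from every train link.

Consider a train $u$ of the itinerary at a clear location. It lies between two good moves. If its midpoint were not remote, both moves would have type (M1), and both neighbours of the midpoint on $P$ would be remote. But a vertex within $R-1$ of a body has a neighbour within $R-1$ of that body. So the midpoint is remote.

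After $u$, the itinerary makes moves (M1) without switching, until it has made $k$ of them or it makes a move (M3). In both cases the second half of $u$ lies on $P$. The same holds for the first half, so $u$ is canonical. Conversely, by (F1), each clear remote vertex is the midpoint of a train of the itinerary, and we have just seen that this is the canonical train.

Now consider a crossing of $P$ with clear body. An edge of this body does not lie in a gap, in a train link or, by (F2), in the trace of a train move. So the body is one of those inserted in constructing $P$, and the crossing arises from a state $u$ of the itinerary.

If $u$ occurs at a switch, then the link is a free gap and $u$ is one of its two states. Otherwise $u$ is the crossing itself and lies between two good moves. A good move (M4) covers a gap that is not free, and a good train move does not enter a short gap. So $u$ is adjacent to no free gap. In both cases $u$ is the canonical state at this body.
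\end{proof}

\subsection{A nearly geodetic digraph}

\begin{proposition}\label{prop:nearly}
The group $G$ has a nearly geodetic weighted Cayley digraph.
\end{proposition}

\begin{proof}
For each orbit of moves $u\to v$, take an \emph{ordinary} letter with value $\varphi(u)^{-1}\varphi(v)$ and with the weight of the move. For each element of a fixed finite symmetric generating set of $G$, take a \emph{heavy} letter with that value and with a weight $\rho$ to be chosen below. For now we allow letters with equal or trivial values. Each non-empty path labelled by ordinary letters comes from an itinerary of the same weight, and its vertices are the images under $\varphi$ of the states.

We use two observations. First, every state $u$ lies within bounded distance of $\varphi(u)o$. Second, the definitions of cost and of canonical states are \emph{local}: each slow edge, short gap, free gap and canonical state of an arc is determined by the part of the arc within a fixed distance of it. Hence there is a constant $C$ such that
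\[|N(PP')-N(P)-N(P')|\leq C\]
whenever $PP'$ is an arc. Also $N(P)$ is non-negative and at most $Q+1$ times the length of $P$. Write $N(x,y)$ for the cost of the arc from $x$ to $y$. Cutting three arcs at the centre of the tripod spanned by $x,y,z$ gives
\begin{equation}\label{eq:tri}
N(x,z)\leq N(x,y)+N(y,z)+3C.
\end{equation}

Consider a path of weight $W$ from $g$ to $h$ with $m$ heavy letters. These letters cut it into at most $m+1$ itineraries. Let $P_1,P_2,\dots$ be their traces, and let $b$ be the total number of their bad moves. By \eqref{eq:tri} and the first observation,
\[N(go,ho)\leq\sum_iN(P_i)+C_1(m+1),\]
where the integer $C_1$ depends neither on the path nor on $\rho$. Put $\rho=C_1+1$. Then Lemma~\ref{lem:lower} gives
\begin{equation}\label{eq:low}
W\geq\sum_iN(P_i)+b+\rho m\geq N(go,ho)+b+m-C_1.
\end{equation}

Let $P$ be the arc from $go$ to $ho$, and let $V(g,h)$ be the image under $\varphi$ of its set of canonical states. Every vertex of $P$ is remote or is within $R$ of a body. So either $P$ has bounded length, or its first and last canonical states lie within bounded distance of its ends. The action is proper, so Lemma~\ref{lem:upper}, together with boundedly many heavy letters at each end, gives
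\begin{equation}\label{eq:up}
d(g,h)\leq N(go,ho)+C_2
\end{equation}
for a constant $C_2$.

Now suppose that our path is a geodesic. By \eqref{eq:low} and \eqref{eq:up},
\[b+m\leq C_1+C_2.\]
Under $x\mapsto xo$, the geodesic maps to a uniform quasi-geodesic in $X$. By stability, the endpoints of the arcs $P_i$ lie within bounded distance of $P$, and their projections to $P$ occur in order, up to a bounded error. Since $X$ is a tree, deleting boundedly many edges from the ends of each $P_i$ leaves a subarc of $P$, or nothing. As $m$ is bounded, these subarcs cover all but boundedly many edges of $P$.

By locality, the canonical states of the arcs $P_i$, taken together, differ from those of $P$ in boundedly many elements. By Lemma~\ref{lem:rigid}, they also differ from the states of the itineraries in boundedly many elements. Therefore the vertex set of the geodesic differs from $V(g,h)$ in boundedly many elements. All the bounds are independent of $g$, $h$ and the geodesic, so any two geodesics from $g$ to $h$ differ in boundedly many vertices.

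Finally, discard the letters with trivial value, and keep one letter of least weight for each other value. This leaves $d$ unchanged and creates no new geodesics.
\end{proof}

We can now prove the main results. The standing assumptions on $G$ are no longer in force.

\ThmB*

\begin{proof}
Conditions (2) and (3) are equivalent by Lemma~\ref{lem:central}.

Assume (1). By Theorem~\ref{thmA}, $G$ is hyperbolic and has a geodetic weighted Cayley digraph. By Proposition~\ref{prop:subdivide}, there is a free group $F$ of finite rank such that the hyperbolic group $G\ast F$ has a geodetic Cayley digraph with all weights one. So $G\ast F$ is an fclrrs group, again by Theorem~\ref{thmA}. It satisfies (2) by Theorem~\ref{thm:known}, and hence so does its subgroup $G$.

Assume (3). Since $G$ is hyperbolic, Theorem~\ref{thmA} shows that it suffices to find a geodetic weighted Cayley digraph. If $G$ is finite, take all non-trivial elements with weight one. If $G$ is infinite and virtually cyclic, it has a finite normal subgroup whose quotient is infinite cyclic or infinite dihedral. That subgroup is centralized by a subgroup of finite index, so it is trivial, and the standard Cayley graph of $G$ is a line. In all other cases, apply Propositions~\ref{prop:nearly} and~\ref{prop:ties}.
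\end{proof}

\ThmC*

\begin{proof}
The proof of Theorem~\ref{thmB} shows that (1) implies (2), and clearly (2) implies (3). By Theorem~\ref{thm:known}, a subgroup of an fclrrs group is virtually free and contains no $\Z\times\Z/p\Z$. So (3) implies (1).
\end{proof}

\begin{remark}\label{rem:amalgam}
Let $G=A\ast_CB$, where $A$ and $B$ are finite and $C$ is malnormal in $B$. An arc of length three in the Bass--Serre tree has an interior vertex of type $B$, so its pointwise stabilizer is trivial. By Lemma~\ref{lem:central}, Theorems~\ref{thmB} and~\ref{thmC} apply to $G$. Carvalho's group is an example. Suppose also that $C$ is non-trivial and is proper in both factors. Then $A$ and $B$ intersect non-trivially and generate an infinite group. Two finite subgroups of a plain group cannot do this, so neither $G$ nor the fclrrs group $G\ast F$ is plain.
\end{remark}

\section{An algorithm}

Theorem~\ref{thmB} and Lemma~\ref{lem:central} turn the existence of a rewriting system into a question about fixed arcs in a tree. This question can be answered in the quotient graph.

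\ThmD*

\begin{proof}
For an oriented edge $e$ of the graph of groups, write $\bar e$ for its reverse and $G_e=G_{\bar e}$ for its group. Let $\alpha_e$ be the embedding of $G_e$ in the group of the initial vertex of $e$.

Build a digraph $D$ whose vertices are the pairs $(e,c)$ with $c\in G_e\setminus\{1\}$. Draw an arrow from $(e,c)$ to $(f,c')$ if $e$ ends at the vertex $v$ where $f$ begins, and there is $a\in G_v$ such that
\[\alpha_{\bar e}(c)=a\,\alpha_f(c')\,a^{-1},\]
where we require $a\notin\alpha_f(G_f)$ in the case $f=\bar e$.

The edges of the Bass--Serre tree that leave a lift of $v$ correspond to the pairs $(f,\,a\alpha_f(G_f))$, and such an edge has stabilizer $a\alpha_f(G_f)a^{-1}$. So the arrows record the ways in which an arc fixed by a non-trivial element extends, without backtracking, by one more fixed edge. By induction on $n$, some non-trivial element fixes an arc of length $n$ if and only if $D$ has a directed walk with $n$ vertices.

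The fundamental group is finitely generated and virtually free \cite{KPS}. By Lemma~\ref{lem:central}, it satisfies the conditions of Theorem~\ref{thmB} exactly when $D$ has no directed cycle. We can construct $D$ and test it for cycles in polynomial time.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMO}
J.~Avenhaus, K.~Madlener and F.~Otto, Groups presented by finite two-monadic Church--Rosser Thue systems, \emph{Trans. Amer. Math. Soc.} 297 (1986), 427--443.

\bibitem{BO}
R.~V. Book and F.~Otto, \emph{String-Rewriting Systems}, Springer, 1993.

\bibitem{BH}
M.~R. Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{Carvalho}
A.~Carvalho, A non-plain virtually free group with a strictly $2$-geodetic Cayley graph, arXiv:2610.04491, 2026.

\bibitem{Diekert}
V.~Diekert, Some remarks on presentations by finite Church--Rosser Thue systems, in \emph{STACS 87}, Lecture Notes in Comput. Sci. 247, Springer, 1987, 272--285.

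\bibitem{EisP}
A.~Eisenberg and A.~Piggott, Gilman's conjecture, \emph{J. Algebra} 517 (2019), 167--185.

\bibitem{EP20}
M.~Elder and A.~Piggott, Rewriting systems, plain groups, and geodetic graphs, \emph{Theoret. Comput. Sci.} 903 (2022), 134--144.

\bibitem{EP21}
M.~Elder and A.~Piggott, On groups presented by inverse-closed finite convergent length-reducing rewriting systems, arXiv preprint, June 2021.

\bibitem{EPT}
M.~Elder, A.~Piggott and K.~Townsend, On $k$-geodetic graphs and groups, arXiv:2211.13397, 2022.

\bibitem{Erdos}
P.~Erd\H{o}s, On a problem in graph theory, \emph{Math. Gaz.} 47 (1963), 220--223.

\bibitem{GHHR}
R.~H. Gilman, S.~Hermiller, D.~F. Holt and S.~Rees, A characterisation of virtually free groups, \emph{Arch. Math. (Basel)} 89 (2007), 289--295.

\bibitem{Gromov}
M.~Gromov, Hyperbolic groups, in \emph{Essays in Group Theory}, Math. Sci. Res. Inst. Publ. 8, Springer, 1987, 75--263.

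\bibitem{KPS}
A.~Karrass, A.~Pietrowski and D.~Solitar, Finite and infinite cyclic extensions of free groups, \emph{J. Austral. Math. Soc.} 16 (1973), 458--466.

\bibitem{Kfoury}
A.~Kfoury, String rewriting systems: brief introduction and sample of open problems, arXiv:2608.19397, 2026.

\bibitem{MO87}
K.~Madlener and F.~Otto, Groups presented by certain classes of finite length-reducing string-rewriting systems, in \emph{Rewriting Techniques and Applications}, Lecture Notes in Comput. Sci. 256, Springer, 1987, 133--144.

\bibitem{MO88}
K.~Madlener and F.~Otto, Commutativity in groups presented by finite Church--Rosser Thue systems, \emph{RAIRO Inform. Th\'eor. Appl.} 22 (1988), 93--111.

\bibitem{MO89}
K.~Madlener and F.~Otto, About the descriptive power of certain classes of finite string-rewriting systems, \emph{Theoret. Comput. Sci.} 67 (1989), 143--172.

\bibitem{Pap}
P.~Papasoglu, \emph{Geometric Methods in Group Theory}, PhD thesis, Columbia University, 1993.

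\bibitem{Serre}
J.-P. Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
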